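\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\newcommand{\less}{\setminus}
\newcommand{\mc}{\mathcal}

\title{Every graph with no $H$ minor is $(|H|-1)$-colorable\\ when $H$ has small separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Seymour's $H$-Hadwiger's Conjecture asserts, for a graph $H$ on $t$ vertices, that every graph with no $H$ minor is $(t-1)$-colorable. We prove it whenever the deletion of at most $ct$ vertices from $H$ leaves components of order at most $t^c$, where $c>0$ is an absolute constant. Hence the conjecture holds for all but finitely many planar graphs $H$, and for all but finitely many members of any proper minor-closed class. It also follows that the Woodall--Seymour conjecture on $K_{s,t}$ minors holds for $t\ge Cs$; the best previous range, due to Kostochka, was $t>C(s\log s)^3$. In the other direction, we deduce from the recent counterexample to Hadwiger's Conjecture that $H$-Hadwiger's Conjecture fails for almost all graphs $H$, and for infinitely many graphs $H$ of bounded degree.
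\end{abstract}

\section{Introduction}

Graphs are finite and simple throughout. We write $|G|$, $e(G)$, $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the order, number of edges, independence number, clique number and chromatic number of a graph $G$, and $[k]$ for $\{1,\dots,k\}$. We say that $G$ has an \emph{$H$ minor} if some subgraph of $G$ can be contracted to $H$. The largest $t$ for which $G$ has a $K_t$ minor is denoted by $h(G)$. The graph $K^*_{s,t}$ is obtained from $K_{s,t}$ by turning the part of size $s$ into a clique.

The questions studied here descend from the following conjecture.

\begin{conj}[Hadwiger's Conjecture~\cite{Had}]\label{HC}
Every graph with no $K_t$ minor is $(t-1)$-colorable.
\end{conj}

Conjecture~\ref{HC} holds for $t\le6$; the last of these cases is due to Robertson, Seymour and Thomas~\cite{RST}. For large $t$, Reed and Seymour~\cite{ReedSey} bounded the fractional chromatic number by $2h(G)$. After a series of improvements including \cite{NPS,DP}, Norin and Steiner~\cite{NS} proved in 2026 that $\chi(G)=O(h(G))$. In the same year OpenAI~\cite{OAI} disproved Conjecture~\ref{HC} for large $t$. The exact bound $t-1$ can therefore survive only for excluded minors other than large cliques. This is the subject of a relaxation proposed by Seymour in 2017 (see \cite{K96,NT}).

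\begin{conj}[$H$-Hadwiger's Conjecture]\label{HHC}
Let $H$ be a graph on $t$ vertices. Every graph with no $H$ minor is $(t-1)$-colorable.
\end{conj}

The graph $K_{t-1}$ shows that $t-1$ colors are needed for every $H$, and the problem is now to decide for which $H$ they suffice. Much of the work concerns small graphs. Lafferty and Song~\cite{K84,K96} proved that a graph is $7$-colorable if it has no minor with eight vertices and $24$ edges, and $8$-colorable if it has no minor with nine vertices and $30$ edges. This settles certain graphs $H$ on eight and nine vertices. Following work of Dvo\v{r}\'ak, Norin and Rahman~\cite{DNR}, Kawarabayashi and Simon~\cite{KS} and Erginsoy~\cite{Erg} settled the case where $H$ is $K_7$ minus an edge.

For large $H$, the best-known special case predates Conjecture~\ref{HHC}.

\begin{conj}[Woodall~\cite{Woodall}, Seymour]\label{WS}
Every graph with no $K_{s,t}$ minor is $(s+t-1)$-colorable.
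\end{conj}

Kostochka~\cite{Kos10,Kos14} proved Conjecture~\ref{WS}, even for $K^*_{s,t}$, when $t>C(s\log s)^3$. Norin and Turcotte~\cite{NT} proved Conjecture~\ref{HHC} for all sufficiently large bipartite graphs of bounded maximum degree in any class with strongly sublinear separators. Here a class has \emph{strongly sublinear separators} if it is closed under taking subgraphs and, for some $\beta<1$, each $n$-vertex member has a set of $O(n^\beta)$ vertices whose deletion leaves components of order at most $2n/3$. Our main result contains both of these coloring theorems.

\begin{restatable}{thm}{main}\label{t:main}
There is an absolute constant $c>0$ with the following property. Let $H$ be a graph on $t$ vertices with a set $X$ of at most $ct$ vertices such that every component of $H\less X$ has at most $t^c$ vertices. Then every graph with no $H$ minor is $(t-1)$-colorable.
\end{restatable}

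There is no restriction on the edges incident with $X$, or on the edges inside the components. In particular $H$ may have quadratically many edges and a clique of linear size. Taking $H=K^*_{s,t}$ and $C=1/c$, we obtain Conjecture~\ref{WS} in a linear range.

\begin{cor}\label{c:kst}
There is an absolute constant $C$ such that, for all positive integers $s$ and $t\ge Cs$, every graph with no $K^*_{s,t}$ minor is $(s+t-1)$-colorable. In particular, so is every graph with no $K_{s,t}$ minor.
\end{cor}

For $K^*_{s,t}$ this is best possible up to the value of $C$. Indeed, the $n$-vertex graphs of \cite{OAI} satisfy $\chi\ge n/2$ and $h<26n/75+2/3$, so the first statement is false with $C=2/5$. Moreover, Corollary~\ref{c:kst} cannot be proved by degeneracy: Steiner~\cite{Steiner} showed that its list coloring analogue fails whenever $s$ is large and $t/s\ge1$ is bounded. Our constant $C$ is very large, and Conjecture~\ref{WS} remains open in general for $s\le t<Cs$.

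If $H$ lies in a class with strongly sublinear separators, then the standard recursive splitting~\cite{LT} reduces it to components of order at most $m$ by deleting $O(|H|/m^{1-\beta})$ vertices. With $m=|H|^c$ this is $o(|H|)$. Every proper minor-closed class has strongly sublinear separators~\cite{AST}. Thus, for the purpose of coloring, both the bipartiteness and the degree bound in \cite{NT} can be dropped.

\begin{cor}\label{c:sep}
In every class with strongly sublinear separators, $H$-Hadwiger's Conjecture holds for all but finitely many graphs $H$. This applies to planar graphs and to every proper minor-closed class.
\end{cor}

Some separation hypothesis is needed in Theorem~\ref{t:main}, and sparsity cannot replace it. We show this by blowing up one of the graphs of \cite{OAI}.

\begin{restatable}{thm}{expander}\label{t:false}
There is a constant $\delta>0$ such that the following holds for all sufficiently large $t$. Let $H$ be a graph on $t$ vertices with an edge between every two disjoint sets of at least $\delta t$ vertices. Then some graph with no $H$ minor has chromatic number at least $4t/3$. In particular, $H$-Hadwiger's Conjecture fails for almost all graphs $H$, and for infinitely many regular graphs $H$ of some fixed degree.
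\end{restatable}

The main tool for Theorem~\ref{t:main} is a partial coloring procedure (Theorems~\ref{t:free} and~\ref{t:rooted}). Like the arguments of Duchet and Meyniel~\cite{DM} and Reed and Seymour~\cite{ReedSey}, it grows pairwise adjacent connected sets, each containing a color class. Unlike them, it grows many overlapping systems of such sets at once, so that the vertices one system uses as connectors are colored by the others. Each vertex left uncolored is adjacent to all the current sets of all but two systems. A first run of the procedure shows that a minimal counterexample has a clique on nearly $t$ vertices. A second run, started from this clique, supplies the missing branch sets.

Section~\ref{s:tools} contains the definitions and tools. Theorem~\ref{t:main} is proved in Section~\ref{s:coloring}, the two partial coloring theorems in Section~\ref{s:partial}, and Theorem~\ref{t:false} in Section~\ref{s:false}.

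\section{Notation and tools}\label{s:tools}

Let $G$ be a graph. For $A\subseteq V(G)$, we write $G[A]$ for the subgraph induced by $A$, and $G\less A$ for $G[V(G)\less A]$. The set $A$ is \emph{connected} if it is nonempty and $G[A]$ is connected. Two disjoint sets are \emph{adjacent} if some edge joins them, and \emph{anticomplete} otherwise. We often identify a component with its vertex set.

A \emph{$k$-model}, or \emph{clique model of order $k$}, is a family of $k$ pairwise disjoint, pairwise adjacent connected sets. Thus $G$ has a $k$-model if and only if $h(G)\ge k$. An \emph{$M$-tiling} is a family of pairwise disjoint connected sets that can be partitioned into $M$-models. A family $\mc S$ is \emph{complete} to a family $\mc F$ if every member of $\mc S$ is disjoint from and adjacent to every member of $\mc F$.

An \emph{elimination order} of $G$ is a partial order $\preceq$ on $V(G)$ such that the ends of each edge are comparable and $\{u\mid u\preceq v\}$ is a chain for each vertex $v$. It restricts to an elimination order of every induced subgraph.

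\begin{lem}\label{l:root}
In an elimination order, every connected set $B$ has a least element $\rho(B)$, called its \emph{root}. The roots of the members of a clique model form a chain.
\end{lem}

\begin{proof}
Let $u$ be minimal in $B$. If $v\succeq u$ and $v'\in B$ is adjacent to $v$, then $v'$ is comparable with $u$, and so $v'\succeq u$. As $B$ is connected, $u$ is its least element. If $B$ and $B'$ are adjacent connected sets, then $\rho(B\cup B')$ is one of $\rho(B)$ and $\rho(B')$, so these two are comparable.
\end{proof}

We use four known results. The first is the theorem of Norin and Steiner, with an explicit constant of Postle and Wood. The value of the constant is unimportant here.

\begin{thm}[Norin and Steiner~\cite{NS}, Postle and Wood~\cite{PW}]\label{t:linear}
Every graph $G$ satisfies $\chi(G)\le\lambda h(G)$, where $\lambda:=200$.
\end{thm}

A graph is \emph{$t$-contraction-critical} if it has chromatic number $t$ and all its proper minors are $(t-1)$-colorable.

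\begin{thm}[Kawarabayashi~\cite{Kaw}]\label{t:conn}
Every non-complete $t$-contraction-critical graph is $\lceil 2t/27\rceil$-connected.
\end{thm}

The \emph{density} of a non-null graph $G$ is $e(G)/|G|$.

\begin{thm}[Kostochka~\cite{Kos84}, Thomason~\cite{Tho}]\label{t:KT}
Graphs with no $K_t$ minor have density $O(t\sqrt{\log t})$.
\end{thm}

The next statement is a special case of the density increment theorem of \cite{NPS}.

\begin{thm}[Norin, Postle and Song~\cite{NPS}]\label{t:increment}
There is a constant $C_0$ with the following property. Let $G$ have density $d\ge C_0$, let $D\ge d$, and let $\sigma:=D/d$. Then $G$ has a minor of density at least $D$, or a subgraph with at most $C_0\sigma^2D$ vertices and density at least $d/(C_0\sigma)$.
\end{thm}

Finally, we state our two partial coloring theorems. In both of them, sets belonging to different indices $i$ may overlap.

\begin{thm}\label{t:free}
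Let $G$ be a graph, and let $w\ge3$ and $a\ge1$ be integers. There exist a set $L\subseteq V(G)$, an elimination order $\preceq$ of $G[L]$, and for each $i\in[w]$ a family $\mc B_i$ of pairwise disjoint connected subsets of $V(G)\less L$ with subfamilies $\mc B_i(v)$ for $v\in L$, such that
\begin{enumerate}[(a)]
\item $\chi(G\less L)\le wa$;
\item for each $v\in L$ there are at least $w-2$ indices $i$ such that $\mc B_i(v)$ is an $a$-model and $v$ has a neighbor in each of its members;
\item if $u\preceq v\preceq v'$, then $\mc B_i(u)\cap\mc B_i(v')\subseteq\mc B_i(v)$ for every $i\in[w]$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:rooted}
Let $Q$ be a clique of a graph $G$, partitioned into $Q_1,\dots,Q_w$, where $w\ge3$. There exist a set $L\subseteq V(G)\less Q$, an elimination order $\preceq$ of $G[L]$, a proper coloring of $G\less L$ with color set $Q$, connected sets $B_q\subseteq V(G)\less L$ for $q\in Q$, and sets $D(v)\subseteq Q$ for $v\in L$, such that
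\begin{enumerate}[(a)]
\item $B_q\cap Q=\{q\}$, every vertex of color $q$ lies in $B_q$, and for each $i\in[w]$ the sets $B_q$ with $q\in Q_i$ are pairwise disjoint;
\item for each $v\in L$, the set $A(v):=\{q\in Q\mid v\text{ has no neighbor in }B_q\}$ contains $D(v)$, and $A(v)\less D(v)$ meets at most two of $Q_1,\dots,Q_w$;
\item if $u\preceq v$, then $D(u)\subseteq D(v)$.
\end{enumerate}
\end{thm}

The proofs of these two theorems use no other results. Since $a=h(G)$ forces $L=\emptyset$ in Theorem~\ref{t:free}, that theorem also implies Theorem~\ref{t:linear}, which we quote only for convenience.

\section{Coloring graphs with no $H$ minor}\label{s:coloring}

We begin with a lemma that merges several clique models in a highly connected graph while destroying few other sets. Minors are assembled from pieces in a similar spirit in \cite{NPS,NT}. Applying Menger's Theorem to paths that use each vertex at most twice is a known device; see \cite{DP}.

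\begin{lem}\label{l:link}
Let $r,s\ge1$ and let $G$ be $2rs$-connected. Let $\mc F$ be a family of pairwise disjoint connected sets, partitioned into $\mc K_1,\mc L_1,\dots,\mc K_r,\mc L_r$. Suppose each $\mc K_j$ is a clique model of order at least $6r^2s$ that is complete to the possibly empty family $\mc L_j$. Then some $s$-model of $G$ is complete to a subfamily of $\mc F$ with at least $|\mc F|-6r^2s$ members.
\end{lem}

\begin{proof}
We may assume that $r\ge2$. Let $k:=(r-1)s$. Choose $2k$ members of $\mc K_1$ and $2s$ members of each of $\mc K_2,\dots,\mc K_r$. Call these $4k$ members \emph{initial}, mark them, and pick one vertex in each. By Menger's Theorem, $2k$ disjoint paths join the vertices picked from $\mc K_1$ to the other picked vertices.

For each of these paths $P$ and each $j\in[r]$ in turn, we do the following. If $P$ meets an unmarked member of $\mc K_j\cup\mc L_j$, let $u$ and $v$ be its first and last vertices in such members. The members containing $u$ and $v$, together with any unmarked member of $\mc K_j$, have a connected union. Replace the subpath of $P$ from $u$ to $v$ by a path in this union, and mark these at most three members.

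At the end, the paths meet no unmarked member. Each member was used for at most one replacement, and no initial member was used. Hence each vertex lies on at most two paths, and each vertex of an initial member lies on at most one. Now choose $k$ unmarked members of $\mc K_1$, called \emph{sources}, and $s$ unmarked members of each other $\mc K_j$, called \emph{sinks}, and mark them. In total we mark at most $4k+6kr+2k<6r^2s$ members, so all our choices were possible.

Contract each source and each sink to a vertex. To each path add the two initial members containing its ends, a source, and a sink from the same $\mc K_j$ as its last end. Do this so that each source and each sink is used exactly twice. We obtain $2k$ connected sets, each containing a source and a sink, with no vertex in three of them. No set of fewer than $k$ vertices meets them all. By Menger's Theorem, their union contains $k$ disjoint paths from the $k$ sources to the $k$ sinks.

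Divide these paths into $s$ groups, each with one sink from each of $\mc K_2,\dots,\mc K_r$, and undo the contractions. Since the sources are pairwise adjacent, the unions of the groups form an $s$-model. Each union contains a member of every $\mc K_j$ and avoids all unmarked members. So this model is complete to the family of unmarked members.
\end{proof}

The next lemma combines the argument of Duchet and Meyniel~\cite{DM} with the Erd\H{o}s--Szekeres recursion for Ramsey numbers.

\begin{lem}\label{l:ramsey}
Let $j,M\ge1$ be integers, and let $J$ be a graph with $\alpha(J)=\alpha$. If $J$ has no $M$-model whose members each have at most $2j-1$ vertices, then $|J|\le2\alpha M^{\lceil\alpha/j\rceil}$.
\end{lem}

\begin{proof}
We use induction on $|J|$. We may assume that $J$ is non-null, so $M\ge2$. Since the independence number is additive over components, we may also assume that $J$ is connected. Let $e:=\lceil\alpha/j\rceil$.

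Start with $B=I=\{v\}$ for some vertex $v$. While $|I|<j$ and some vertex is at distance two from $B$, add that vertex to both $I$ and $B$, and add to $B$ a vertex joining it to the old set $B$. At the end $B$ is connected, $I\subseteq B$ is independent, and $|B|=2|I|-1\le 2j-1$. Let $N$ be the set of vertices outside $B$ with a neighbor in $B$, and let $R:=V(J)\less(B\cup N)$. Then $\alpha(J[R])\le\alpha-|I|$, and either $R=\emptyset$ or $|I|=j$. By induction,
\[|B|+|R|\le2|I|+2(\alpha-|I|)M^{e-1}\le2\alpha M^{e-1}.\]
Any $(M-1)$-model in $J[N]$ extends to an $M$-model by adding $B$, so $|N|\le2\alpha(M-1)^e$ by induction. Finally, $M^{e-1}+(M-1)^e\le M^e$.
\end{proof}

We now show that a graph has a tiling with noticeably more members than its chromatic number, unless a single clique accounts for almost all the colors.

\begin{lem}\label{l:tiling}
Let $0<\eta\le1/10$ with $1/\eta$ an integer, and let $x$ be sufficiently large in terms of $\eta$. Let $M\le x^{\eta/40}$ be a positive integer, and let $J$ be a graph with an elimination order and with $\chi(J)\ge x$. Then either $\omega(J)\ge(1-5\eta)x$, or $J$ has an $M$-tiling with at least $(1+\eta)x$ members whose roots are covered by $4\lambda/\eta$ chains.
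\end{lem}

\begin{proof}
Suppose there is no such tiling. Let $p:=4\lambda/\eta$. For $v\in V(J)$, let $J_v:=J[\{u\mid u\succeq v\}]$, and call $v$ \emph{heavy} if $\chi(J_v)\ge\eta x$. If $v$ is heavy, then $J_v$ has a clique model of order at least $\eta x/\lambda$ by Theorem~\ref{t:linear}. This model contains an $M$-tiling with at least $\eta x/(2\lambda)$ members, and its roots form a chain by Lemma~\ref{l:root}. Incomparable vertices $v$ have disjoint graphs $J_v$, and $p\cdot\eta x/(2\lambda)=2x$. Hence there are no $p$ pairwise incomparable heavy vertices.

The set $Y$ of heavy vertices therefore has fewer than $p$ maximal elements, and so is covered by $p$ chains. Thus
\[\text{every $M$-tiling of $J[Y]$ has fewer than $(1+\eta)x$ members.}\tag{$*$}\]
In particular $h(J[Y])<2x$. Each component of $J\less Y$ lies in $J_v$ for its root $v\notin Y$. So $\chi(J\less Y)<\eta x$, and $\chi(J[Y])\ge(1-\eta)x$.

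Let $n:=\lceil2\log_2x\rceil$. For $i=0,1,\dots,n$ in turn, choose in what remains of $J[Y]$ a maximal $M$-tiling whose members each have at most $2^{i+1}-1$ vertices, and delete the union $Y_i$ of its members. Let $\mu_i$ be the number of its members, and let $Y'$ be the final remainder. By ($*$), $\sum_i\mu_i<(1+\eta)x$.

We first show that $\chi(J[Y'])\le\eta x/2$. Otherwise $J[Y']$ has a subgraph of density at least $\eta x/5$. By Theorem~\ref{t:KT}, this subgraph has no minor of density at least $D:=x^{1.1}$. Theorem~\ref{t:increment}, with $\sigma\le5x^{0.1}/\eta$, then gives a subgraph of $J[Y']$ with at most $x^2$ vertices and density at least $x^{0.8}$. It has an $M$-model by Theorem~\ref{t:KT}, contrary to the maximality of the last tiling.

Next let $i\in[n]$, $j:=2^{i-1}$ and $e:=20/\eta$, so that $M^e\le\sqrt x$. By the maximality of the previous tiling, Lemma~\ref{l:ramsey} applies to every induced subgraph $J'$ of $J[Y_i]$. Hence either $\alpha(J')>ej$ or $\alpha(J')\ge|J'|/(2\sqrt x)$. Color $J[Y_i]$ by repeatedly removing a maximum independent set. The first alternative occurs at most $|Y_i|/(ej)\le4\mu_i/e$ times. Since $|Y_i|\le8x^3$, the second occurs $O(\sqrt x\log x)$ times. Therefore
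\[\chi(J[Y_1\cup\dots\cup Y_n])\le 4(1+\eta)x/e+O(\sqrt x\log^2x)\le\eta x/2.\]

It follows that $\chi(J[Y_0])\ge(1-2\eta)x$, while $|Y_0|=\mu_0<(1+\eta)x$. In an optimal coloring of $J[Y_0]$, the color classes of size one form a clique. Thus $\omega(J)\ge2\chi(J[Y_0])-|Y_0|\ge(1-5\eta)x$.
\end{proof}

With these lemmas in hand we turn to the main theorem.

\main*

\begin{proof}
Define the absolute constants
\[\eta:=\frac1{10^5\lambda^2},\qquad w:=\frac{20}\eta,\qquad p:=\frac{4\lambda}\eta,\qquad r_0:=4w^2p,\qquad c:=\frac1{10r_0^3w^2}.\]
It suffices to treat $t\ge t_0$ for an absolute constant $t_0$. Indeed, we may afterwards decrease $c$ so that $ct_0<1$ and $t_0^c<2$. For $t<t_0$ the hypothesis then makes $H$ edgeless, and the conclusion is trivial.

So let $t$ be large. We may assume that $X\ne\emptyset$. Put $s:=|X|$, $m:=\lfloor t^c\rfloor$ and $b:=\lfloor t/w^2\rfloor$. Suppose some graph $G$ with no $H$ minor is not $(t-1)$-colorable, and choose $G$ minor-minimal. Then $G$ is $t$-contraction-critical and $\omega(G)<t$. By Theorem~\ref{t:conn} and the choice of $c$,
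\[G\text{ is $2r_0s$-connected,}\qquad\text{and}\qquad 6r_0^2s\le\min\{\lfloor b/r_0\rfloor,\ \eta t/2\}.\]
Thus Lemma~\ref{l:link} applies whenever $r\le r_0$ and each $\mc K_j$ has order at least $\lfloor b/r_0\rfloor$, and it discards at most $\eta t/2$ members.

\begin{claim}\label{c:embed}
Let $\mc F$ be a family of pairwise disjoint connected sets that can be partitioned into at most $g$ clique models. If some $s$-model is complete to $\mc F$, then $|\mc F|<t+gm$.
\end{claim}

\begin{proof}
Suppose $|\mc F|\ge t+gm$. Represent $X$ by the $s$-model. Take the components of $H\less X$ one at a time, and represent each by unused members of a single clique model. At every step more than $gm$ members are unused, so some model has enough room. This gives an $H$ minor, a contradiction.
\end{proof}

\begin{claim}\label{c:clique}
$\omega(G)\ge(1-6\eta)t$.
\end{claim}

\begin{proof}
Suppose not. Apply Theorem~\ref{t:free} with $a:=2b$. As $wa\le\eta t/10$, we have $\chi(G[L])\ge x:=(1-\eta/10)t$. Since $(1-5\eta)x\ge(1-6\eta)t$, Lemma~\ref{l:tiling} with $M:=wm$ gives an $M$-tiling $\mc T$ of $G[L]$ with $|\mc T|\ge(1+\eta)x$ whose roots are covered by $p$ chains. By Theorem~\ref{t:free}(b) and averaging, there are an index $i$ and a subfamily $\mc T'\subseteq\mc T$ with $|\mc T'|\ge(1-2/w)|\mc T|$ such that the following holds: if $v$ is the root of a member of $\mc T'$, then $\mc B_i(v)$ is a $2b$-model and $v$ has a neighbor in each of its members.

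Partition the roots of the members of $\mc T'$ into at most $p$ chains. We cut each chain into intervals with first elements $u_1\prec u_2\prec\cdots$. Here $u_1$ is the first element of the chain, and $u_{j+1}$ is the first element after $u_j$, if there is one, with $|\mc B_i(u_j)\cap\mc B_i(u_{j+1})|<b$.

By Theorem~\ref{t:free}(c), the clique models $\mc B_i(u_j)\less\mc B_i(u_{j+1})$ arising from one chain are pairwise disjoint subfamilies of $\mc B_i$. Each has order at least $b+1>t/w^2$. Suppose a chain has more than $4w^2$ intervals, and apply Lemma~\ref{l:link} to $4w^2$ of these models. We obtain an $s$-model complete to at least $3t$ of their members, contrary to Claim~\ref{c:embed}. Hence the total number $r$ of intervals is at most $r_0$.

Consider an interval with first element $u$ and last element $u'$. The model $\mc B_i(u)\cap\mc B_i(u')$ has order at least $b$, and by Theorem~\ref{t:free}(c) it is contained in $\mc B_i(v)$ for every $v$ in the interval. From these $r$ models, greedily choose pairwise disjoint subfamilies $\mc K_1,\dots,\mc K_r$ of size $\lfloor b/r_0\rfloor$. Let $\mc L_j$ consist of the members of $\mc T'$ whose roots lie in the $j$-th interval. Then $\mc K_j$ is complete to $\mc L_j$. All these sets are pairwise disjoint, because the members of $\mc B_i$ avoid $L$.

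By Lemma~\ref{l:link}, some $s$-model is complete to a family $\mc F\subseteq\mc T'$ with $|\mc F|\ge|\mc T'|-\eta t/2$. This family can be partitioned into at most $g:=|\mc T|/M$ clique models, and
\[|\mc F|-gm\ge\Big(1-\frac3w\Big)|\mc T|-\frac{\eta t}2\ge\Big(1-\frac{3\eta}{20}\Big)(1+\eta)\Big(1-\frac\eta{10}\Big)t-\frac{\eta t}2\ge t,\]
contrary to Claim~\ref{c:embed}.
\end{proof}

Let $Q$ be a maximum clique of $G$, and put $d:=t-|Q|$ and $y:=\lceil7\lambda\eta t\rceil$. Then $1\le d\le6\eta t$, and so $\lambda d\le y$.

\begin{claim}\label{c:rest}
$\chi(G\less Q)\le y$.
\end{claim}

\begin{proof}
Otherwise, by Theorem~\ref{t:linear}, $G\less Q$ has a clique model of order at least $7\eta t$. Apply Lemma~\ref{l:link} to this model and the model formed by the single vertices of $Q$. We obtain an $s$-model complete to at least $(1+\eta/2)t\ge t+2m$ of their members, contrary to Claim~\ref{c:embed}.
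\end{proof}

It remains to find $d$ suitable branch sets outside $Q$. Partition $Q$ into $Q_1,\dots,Q_{30}$, each of size at least $t/40$. From now on, $L$, $\preceq$, $B_q$, $D(v)$ and $A(v)$ are as given by Theorem~\ref{t:rooted} for this partition.

Let $U\subseteq L$ and $Z\subseteq Q$. The pair $(U,Z)$ is \emph{admissible} if $U$ has a partition into sets $R$ and $R'$ such that $A(v)\subseteq Z$ for every $v\in R$, and there is an injection $f\colon R'\to Z$ with $f(v)\in A(v)$ for every $v\in R'$. A vertex $v\in L$ is \emph{$i$-good for $Z$} if $A(v)\cap Q_i\subseteq Z$, that is, if $v$ has a neighbor in $B_q$ for every $q\in Q_i\less Z$. This property is preserved when $Z$ grows. By Theorem~\ref{t:rooted}(b),
\[\text{if $D(v)\subseteq Z$, then $v$ is $i$-good for $Z$ for at least $28$ indices $i$.}\tag{$\dagger$}\]
The \emph{deficit} of $(U,Z)$ is
\[\xi:=d-\frac1{30}\sum_{i=1}^{30}\big|\{v\in U\mid v\text{ is $i$-good for }Z\}\big|.\]

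\begin{claim}\label{c:step}
Let $(U,Z)$ be admissible with deficit $\xi>0$, and let $k:=\lceil\xi\rceil$. Then one of the following holds.
\begin{enumerate}[(i)]
\item There is a clique $K\subseteq L\less U$ with $\big|\bigcup_{v\in K}D(v)\less Z\big|\le2\lambda k$, where $|K|=\lceil k/2\rceil$ if $k\ge t^{1/3}$, and $|K|=1$ otherwise.
\item There is a family $\mc T$ of at least $11k/10$ pairwise disjoint connected subsets of $L\less U$ that can be partitioned into at most $2d/m+1$ clique models, with $\big|\bigcup_{B\in\mc T}D(\rho(B))\less Z\big|\le120\lambda y$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $R,R',f$ witness admissibility. The vertices of $R$ are $i$-good for every $i$, so $k\le d-|R|$.

We first observe that $G[L\less U]$ has no proper coloring in which each vertex $v$ receives either a color in $D(v)\less Z$ or one of $k-1$ new colors. Suppose it has one. Combine it with the coloring of $G\less L$, give each $v\in R'$ the color $f(v)$, and give each vertex of $R$ a further new color of its own. A vertex $v\in L$ receives a color $q\in Q$ only if $q\in A(v)$, and then it has no neighbor of color $q$ in $G\less L$. The colors on $R'$ are distinct and lie in $Z$, so they do not appear on $L\less U$. The coloring is therefore proper. It uses at most $|Q|+|R|+k-1\le t-1$ colors, a contradiction.

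Now define
\[L_1:=\{v\in L\less U\mid|D(v)\less Z|<2\lambda k\},\qquad L_2:=\{v\in L\less U\mid|D(v)\less Z|<2\lambda k+y\}.\]
By Theorem~\ref{t:rooted}(c), the union of the sets $D(v)\less Z$ over a chain in $L_1$ has size at most $2\lambda k$. Over a chain in $L_2$ it has size at most $2\lambda k+y\le3y$. If $G[L_2]$ has a $2k$-model, then this model satisfies (ii) by Lemma~\ref{l:root}. So by Theorem~\ref{t:linear} we may assume that $\chi(G[L_2])\le2\lambda k$.

Suppose $\chi(G[L_1])\le k-1$. Color $G[L_1]$ with the new colors. For each component $C$ of $G[L\less(U\cup L_1)]$, choose $\Gamma\subseteq D(\rho(C))\less Z$ of size $2\lambda k$, and color $C\cap L_2$ with $\Gamma$. For each component $C'$ of $C\less L_2$, the set $D(\rho(C'))\less(Z\cup\Gamma)$ has at least $y$ elements, so by Claim~\ref{c:rest} we can color $C'$ with it. By Theorem~\ref{t:rooted}(c), every $v\in L\less(U\cup L_1)$ has now received a color in $D(v)\less Z$. This contradicts the observation above.

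Hence $\chi(G[L_1])\ge k$. If $k<t^{1/3}$, then any vertex of $L_1$ gives (i). Otherwise $m\le k^{1/400}$, and we apply Lemma~\ref{l:tiling} to $G[L_1]$ with $1/10$, $k$ and $m$ in place of $\eta$, $x$ and $M$. Its first outcome gives (i), because a clique is a chain. In its second outcome, keep $\lceil11k/(10m)\rceil$ of the $m$-models. Their roots are covered by $40\lambda$ chains in $L_1$, so (ii) holds.
\end{proof}

Start with the admissible pair $(\emptyset,\emptyset)$, whose deficit is $d$. As long as the deficit $\xi$ is positive and outcome (i) of Claim~\ref{c:step} holds, perform the following \emph{round}. First add $D(v)$ to $Z$ for every $v\in K$. Then add the vertices $v\in K$ to $U$ one at a time. If $A(v)\subseteq Z$, put $v$ in $R$. Otherwise choose $f(v)\in A(v)\less Z$, add $f(v)$ to $Z$, and put $v$ in $R'$. The new pair is admissible. The set $Z$ has grown by at most $3\lambda k$, and by ($\dagger$) the deficit has dropped by at least $14|K|/15$.

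A round with $k\ge t^{1/3}$ has $k\le2\xi$ and lowers the deficit by at least $\xi/3$. So there are $O(\log t)$ such rounds, and their values of $k$ sum to at most $6d$. There are at most $2t^{1/3}$ other rounds. Thus the process stops after at most $3t^{1/3}$ rounds, with
\[|Z|\le18\lambda d+6\lambda t^{2/3}\le19y.\]
If the final deficit $\xi$ is at most zero, let $\mc T:=\emptyset$. Otherwise let $\mc T$ be given by outcome (ii), and add $D(\rho(B))$ to $Z$ for every $B\in\mc T$. In both cases $|Z|\le121\lambda y\le t/100$.

Let $\mc U:=\mc T\cup\{\{v\}\mid v\in U\}$. By ($\dagger$), the number of members of $\mc U$ whose root is $i$-good for $Z$, averaged over $i\in[30]$, is at least
\[d-\xi+\tfrac{14}{15}|\mc T|\ge d,\]
because $\frac{14}{15}\cdot\frac{11}{10}>1$. Fix an index $i$ and a family $\mc U'$ of exactly $d$ such members. Then $\mc U'$ can be partitioned into $g\le3t^{1/3}+2d/m+1$ clique models, and $gm\le3y$. Put
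\[\mc P:=\{B_q\mid q\in Q_i\less Z\},\qquad\mc Q:=\mc P\cup\big\{\{q\}\mid q\in Q\less(Q_i\less Z)\big\}.\]
By Theorem~\ref{t:rooted}(a), $\mc Q$ is a $(t-d)$-model in $G\less L$. Moreover $\mc P$ is complete to $\mc U'$, and
\[|\mc P|\ge t/40-t/100\ge s+gm.\]

We now represent the vertices of $H$ by the $t$ members of $\mc Q\cup\mc U'$. Represent $X$ by $s$ members of $\mc P$. To each of the $g$ clique models in $\mc U'$, assign unused components of $H\less X$ until their total order first reaches or exceeds the order of the model. The excess is less than $m$, and we do not run out of components because $d+gm\le t-s$. Represent these components by all the members of that model together with fewer than $m$ unused members of $\mc P$. These sets are pairwise adjacent, and are adjacent to the sets representing $X$. Every member of $\mc U'$ has now been used, so the remaining components can be represented by the remaining members of $\mc Q$. Hence $G$ has an $H$ minor, and this contradiction proves Theorem~\ref{t:main}.
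\end{proof}

\section{A partial coloring procedure}\label{s:partial}

The procedure rests on the following lemma, which finds a connected set that three systems can color together. We use two elementary facts. A connected graph with at least two vertices has at least two vertices that are not cut vertices. If it has exactly two, then it is a path between them.

\begin{lem}\label{l:tripod}
Let $C$ be a connected graph, let $w\ge3$, and let $\mc N_1,\dots,\mc N_w$ be possibly empty families of nonempty subsets of $V(C)$. Call a set, or a single vertex, \emph{$i$-full} if it meets every member of $\mc N_i$. Suppose no vertex is $i$-full for $w-2$ or more indices $i$. Then there exist a connected set $T$, a set $I$ of three indices, sets $N_i\in\mc N_i$ meeting $T$ for $i\in I$, and a proper coloring $\varphi\colon T\to I$ of $C[T]$ such that $\varphi(v)\ne i$ whenever $v\in N_i$.
\end{lem}

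\begin{proof}
We relabel the indices as we go. The set $V(C)$ is $i$-full for all $i$; let $T_1$ be a minimal connected set with this property. By hypothesis $|T_1|\ge2$. Let $x$ be a non-cut vertex of $C[T_1]$. By minimality, we may assume that $N_1\cap T_1=\{x\}$ for some $N_1\in\mc N_1$.

Let $T_2\subseteq T_1$ be a minimal connected set that contains $x$ and is $i$-full for all $i\ge2$. Again $|T_2|\ge2$, so $C[T_2]$ has a non-cut vertex $y\ne x$. We may assume that $N_2\cap T_2=\{y\}$ for some $N_2\in\mc N_2$. Let $T_3\subseteq T_2$ be a minimal connected set that contains $x$ and $y$ and is $i$-full for all $i\ge3$.

Suppose first that $x$ and $y$ are the only non-cut vertices of $C[T_3]$. Then $T:=T_3$ induces a path from $x$ to $y$. By hypothesis, we may assume that $x\notin N_3$ for some $N_3\in\mc N_3$. This set meets $T$, as $T$ is $3$-full. Give $x$ color $3$, and color the rest of the path alternately with $1$ and $2$ so that $y$ has color $1$. This coloring is as required.

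Suppose next that $C[T_3]$ has a third non-cut vertex $z$. We may assume that $N_3\cap T_3=\{z\}$ for some $N_3\in\mc N_3$. Let $T\subseteq T_3$ be a minimal connected set containing $x$, $y$ and $z$. We must color $C[T]$ from lists, where $x$, $y$ and $z$ have the lists $\{2,3\}$, $\{1,3\}$ and $\{1,2\}$, and all other vertices have the list $\{1,2,3\}$. If $C[T]$ is a tree, we color it greedily.

Otherwise let $F$ be a block of $C[T]$ with at least three vertices. Deleting the edges of $F$ leaves $|F|$ components. Each contains a non-cut vertex of $C[T]$, which must be $x$, $y$ or $z$ by minimality. Thus $F$ is a triangle. By minimality again, the three components are paths, possibly of length zero, from $F$ to $x$, $y$ and $z$. No two vertices of $F$ have the same list of size two, so $F$ can be colored from its lists. The coloring extends greedily along the three paths.
\end{proof}

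\begin{proof}[Proof of Theorems~\ref{t:free} and~\ref{t:rooted}]
Both theorems come from one procedure. It uses disjoint palettes $\Gamma_1,\dots,\Gamma_w$. It maintains a properly colored set $W\subseteq V(G)$, a set $L\subseteq V(G)\less W$, and for each $i\in[w]$ a family $\mc B_i$ of pairwise disjoint connected subsets of $W$. Each member of $\mc B_i$ has a \emph{label} in $\Gamma_i$. Members may grow, and they keep their identity and label when they do.

For Theorem~\ref{t:free}, each palette has $a$ colors, and $W$, $L$ and all the families are initially empty. For Theorem~\ref{t:rooted}, we put $a:=0$ and $\Gamma_i:=Q_i$, and start with $W=Q$, $L=\emptyset$ and $\mc B_i=\{\{q\}\mid q\in Q_i\}$. Here the vertex $q$ has color $q$, and the set $\{q\}$ has label $q$.

An \emph{open component} is a component of $G\less(W\cup L)$. For an open component $C$, let $\mc B_i(C)$ be the family of members of $\mc B_i$ adjacent to $C$. We maintain the following for each $i\in[w]$; both statements hold initially.
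\begin{enumerate}[(1)]
\item Every vertex with a color $\gamma\in\Gamma_i$ lies in a member of $\mc B_i$ with label $\gamma$.
\item For each open component $C$, the members of $\mc B_i(C)$ are pairwise adjacent and have distinct labels.
\end{enumerate}

While there is an open component $C$, let $\mc N_i$ consist of the sets $\{v\in C\mid v\text{ has a neighbor in }B\}$ for $B\in\mc B_i(C)$, and perform the first applicable step below.
\begin{enumerate}[(A)]
\item Suppose that for some $i$ we have $|\mc B_i(C)|<a$ and some vertex $v\in C$ is $i$-full. Choose $\gamma\in\Gamma_i$ that labels no member of $\mc B_i(C)$. Add $v$ to $W$ with color $\gamma$, and add $\{v\}$ to $\mc B_i$ with label $\gamma$.
\item Suppose some vertex $v\in C$ is $i$-full for at least $w-2$ indices $i$. Record $C(v):=C$ and $\mc B_i(v):=\mc B_i(C)$ for all $i$, and add $v$ to $L$.
\item Otherwise, take $T$, $I$, $N_i$ and $\varphi$ from Lemma~\ref{l:tripod}. For $i\in I$, let $B^i\in\mc B_i(C)$ be a member giving rise to $N_i$. Add $T$ to $W$ and to each of the three sets $B^i$. Color each $v\in T$ with the label of $B^{\varphi(v)}$.
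\end{enumerate}

We check the invariants. By (1) and (2), if $v\in C$ has a neighbor of color $\gamma\in\Gamma_i$, then this neighbor lies in the unique member of $\mc B_i(C)$ with label $\gamma$. In (A) there is no such member. In (C) there is no such neighbor for the color given to $v$, because $v\notin N_{\varphi(v)}$. So the coloring stays proper, and (1) is preserved. In (C), each $B^i$ stays connected because $T$ meets $N_i$. The members of each family stay disjoint because at most one of them grows. For a new open component $C'\subseteq C$, every member of $\mc B_i(C')$ either belongs to $\mc B_i(C)$ or is the new set $\{v\}$ of (A). The latter is adjacent to all members of $\mc B_i(C)$ and has a different label. All other open components are anticomplete to $C$ and are unaffected. Hence (2) is preserved.

Each step enlarges $W\cup L$, so the procedure ends with $W=V(G)\less L$. We also have the following property.
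\begin{enumerate}[(1)]
\setcounter{enumi}{2}
\item If at some moment an existing member $B$ is anticomplete to an open component $C$, then $B$ remains disjoint from and anticomplete to the set $C$ until the end.
\end{enumerate}
Indeed, $B$ grows only inside open components adjacent to it. By induction these never lie in $C$. So they lie in the other open components of that moment, which are anticomplete to $C$.

For $u,v\in L$, define $u\preceq v$ if $v\in C(u)$. If $u$ enters $L$ before $v$, then $C(v)$ is either contained in $C(u)\less\{u\}$, or disjoint from and anticomplete to $C(u)$. It follows that $\preceq$ is an elimination order of $G[L]$. From now on each member stands for its final set; growth preserves all adjacencies.

In the setting of Theorem~\ref{t:free}, at most $wa$ colors are used, which gives (a). Suppose $v$ is $i$-full when it enters $L$. Then $|\mc B_i(v)|\ge a$, because step (A) was not applicable. By (2), $\mc B_i(v)$ is an $a$-model, which gives (b). For (c), let $u\preceq v\preceq v'$ and $B\in\mc B_i(u)\less\mc B_i(v)$. When $v$ enters $L$, the member $B$ exists and is anticomplete to $C(v)$. As $C(v')\subseteq C(v)$, (3) gives $B\notin\mc B_i(v')$.

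In the setting of Theorem~\ref{t:rooted}, step (A) never occurs. Let $B_q$ be the member with label $q$. Then (a) follows from (1) and the construction. For $v\in L$, let $D(v)$ be the set of all $q$ such that $B_q$ was anticomplete to $C(v)$ when $v$ entered $L$. By (3), $D(v)\subseteq A(v)$ and (c) holds. If $v$ was $i$-full at that moment, then $A(v)\cap Q_i\subseteq D(v)$. This is so for at least $w-2$ indices $i$, which gives (b).
\end{proof}

\section{Graphs for which $H$-Hadwiger's Conjecture fails}\label{s:false}

A matching is \emph{connected} if every two of its edges are joined by an edge. The following result, from a recent preprint, is used only in this section.

\begin{thm}[OpenAI~\cite{OAI}]\label{t:OAI}
For arbitrarily large $f$, there is a graph $F$ on $f$ vertices with $\alpha(F)\le2$ in which every connected matching has fewer than $f/100$ edges.
\end{thm}

The usual way to bound $h(F)$ from this statement is to count the branch sets with at most two vertices, as in \cite{OAI}. In a large blow-up of one fixed graph $F$, the same count needs only that $H$ is an expander.

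\expander*

\begin{proof}
Fix a graph $F$ from Theorem~\ref{t:OAI} with $f\ge100$. Let $\delta:=1/(100f^2)$ and $t\ge10f$. Obtain $G$ from $F$ by replacing each vertex with a clique of size $\lceil8t/(3f)\rceil$, and each edge with all edges between the two corresponding cliques. Then $n:=|G|$ satisfies $8t/3\le n<8t/3+f<2.8t$. Since $\alpha(G)\le2$, we have $\chi(G)\ge4t/3$.

Suppose $G$ has an $H$ minor, and fix its $t$ branch sets. Call a branch set \emph{small} if it has at most two vertices. Its \emph{type} is its image in $F$, which is a vertex or an edge. Call a type \emph{popular} if at least $\delta t$ small branch sets have that type. There are at most $f^2$ types, so at most $t/100$ small branch sets have an unpopular type.

By the hypothesis on $H$, any two disjoint popular types are joined by an edge of $F$. Let $Y$ be the union of a maximal family of pairwise disjoint popular types. The one-vertex types in this family form a clique. Pairing them up, we obtain a connected matching that covers all but at most one vertex of $Y$. Hence $|Y|\le f/50+1\le3f/100$. Every popular type meets $Y$, so at most $3n/100$ small branch sets have a popular type. All branch sets that are not small have at least three vertices, and therefore
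\[n\ge3t-2\Big(\frac{3n}{100}+\frac t{100}\Big).\]
This gives $n\ge298t/106>2.8t$, a contradiction.

A uniformly random graph on $t$ vertices violates the hypothesis with probability at most $4^t2^{-\delta^2t^2}=o(1)$. By the expander mixing lemma, every non-bipartite Ramanujan graph of degree greater than $4/\delta^2$ satisfies it. There are infinitely many of these for a suitable fixed degree~\cite{LPS}.
\end{proof}

\end{document}
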